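\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Cor}{\mathrm{Cor}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\nr}{\mathrm{nr}}
\renewcommand{\to}{\longrightarrow}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qu}[thm]{Question}
\newenvironment{dem}{\noindent{\bf Proof.}}{\hfill$\square$\medskip}

\begin{document}

\title{Smooth profinite groups: the Independence Theorem.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for pro-$p$-groups satisfying Kummer theory, the conclusions of the Norm Residue Isomorphism Theorem in different degrees are independent of one another. Let $T$ be a finite set of integers $\geq 2$, and let $p$ be a prime congruent to $1$ modulo each of them. We construct a $(1,\infty)$-cyclotomic pair whose cohomology fails to be generated by symbols in the degrees of $T$, while it is so generated, for all closed subgroups, in every other degree. In each degree of $T$, the depth to which classes lift can be prescribed at will. Thus no step of the induction on the degree, in the theorem of Rost and Voevodsky, follows formally from Kummer theory and generation by symbols in lower degrees. Nor does generation by symbols follow from the vanishing of all negligible classes.
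\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Let $p$ be a prime. In a series of articles \cite{DCFOr, DCF1, F2, DCF3}, De Clercq and Florence turned Kummer theory into an axiom for a profinite group: classes in $H^1$ of open subgroups lift modulo higher powers of $p$. Their aim was to deduce the Norm Residue Isomorphism Theorem from this axiom. There are two natural group-theoretic forms of that theorem in degree $n$.

\medskip
$(L_n)$: classes in $H^n(\cdot,\F_p)$ lift modulo higher powers of $p$.

$(S_n)$: classes in $H^n(\cdot,\F_p)$ are sums of products of classes of degree one.
\medskip

Given $(L_1)$, it is clear that $(S_n)$ implies $(L_n)$. The Smoothness Theorem of \cite{DCF3} asserts that $(L_1)$ implies $(L_n)$, modulo $p^2$. The Symbols Conjecture, in the same article, predicts that $(L_1)$ implies $(S_n)$.

One could hope for less. The proof of Rost and Voevodsky \cite{Vo, HW} is an induction on $n$, using new norm varieties at each step. Perhaps only the first few steps need geometry, and the rest is group theory. Or perhaps $(S_n)$ follows formally once all the $(L_m)$ are known. Indeed, Merkurjev \cite{Me} and Gille \cite{Gi} proved that lifting, for all fields, implies the whole theorem.

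We show that neither hope is correct. Our \textit{Independence Theorem} (Theorem \ref{IndTh}) realises every finite pattern of failures of $(S_n)$ and $(L_n)$, for $n\geq 2$, that is compatible with $(S_n)\Rightarrow (L_n)$. It does so for infinitely many primes $p$, depending on the pattern. Its simplest instance contradicts the Smoothness Theorem at every odd prime. We have not tried to locate the faulty step in \cite{DCF3}. We also state at once that our method says nothing about $p=2$.

Let us recall what is known. The Smoothness Conjecture \cite[Conjecture 14.25]{DCFOr}, which is $(S_n)$ up to corestriction, was proved for analytic pro-$p$-groups by Quadrelli \cite{Q}; see also \cite{QW}. It is treated as open in recent work such as \cite{Pa}. Merkurjev and Scavia showed that $(L_1)$ implies the vanishing of triple Massey products \cite{MS1}. They also showed that, in the presence of enough roots of unity, Kummer theory accounts for all negligible classes of degree two, and so disproved a lifting conjecture of Florence \cite{MS2}.

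Here is the idea of the construction. Let $F$ be a henselian field of residue characteristic $p$, such that $K=F(\mu_p)$ is totally ramified of degree $d\geq 2$ over $F$. The group $\Gal(K/F)$ acts on $\mu_p$ by a character $\omega$ of order $d$, and $H^n(F,\F_p)$ is the $\omega^n$-eigenspace of $K^M_n(K)/p$. Now $K^M_n(K)/p$ has two parts. The first comes from principal units. For suitable $F$, we prove that its $\omega^n$-eigenspace is generated in degree one. The second comes from the value group, on which the action is trivial. It is therefore invisible in degree one, and first shows up in degree $d$. If the value group has dimension $d$ modulo $p$, it shows up in no other degree.

The only deep result that we use is the theorem of Rost and Voevodsky itself: for a field $K$ of characteristic not $p$, the Galois symbol
\[K^M_n(K)/p^m \to H^n(K,\mu_{p^m}^{\otimes n})\]
is bijective for all $n,m\geq 1$. The filtration of Milnor $K$-theory by principal units, and the identity of Lemma \ref{lemprod}, come from the work of Bloch and Kato \cite[\S 4]{BK}.

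\section{The Independence Theorem.}

Unless otherwise stated, groups act trivially on $\F_p$, $\Z/p^m$ and $\Z_p$. We follow the terminology of \cite{DCF1, DCF3}. Only the trivial cyclotomic module will be needed.

\begin{defi}
Let $G$ be a profinite group and let $n\geq 1$. A symbol in $H^n(G,\F_p)$ is a cup-product of $n$ classes of degree one. A quasi-symbol is the corestriction of a symbol from an open subgroup.

Let $e\in\N\cup\{\infty\}$. The pair $(G,\Z_p)$ is $(n,e)$-cyclotomic if
\[H^n(H,\Z/p^{e+1})\to H^n(H,\F_p)\]
is onto for every open subgroup $H\subset G$. Here $\Z/p^{\infty}$ stands for $\Z_p$. For $e=0$ the condition is void.
\end{defi}

\begin{rem}\label{remdev}
Suppose that $H^n(H,\Z/p^m)\to H^n(H,\F_p)$ is onto for all finite $m$. Then all the maps $H^n(H,\Z/p^{m+1})\to H^n(H,\Z/p^m)$ are onto. Indeed, modulo the image, a class in the target comes from $H^n(H,p\Z/p^m)$, and one concludes by induction on $m$. Hence $H^n(H,\Z_p)$ surjects onto each $H^n(H,\Z/p^m)$. In particular, $(n,\infty)$-cyclotomic means $(n,e)$-cyclotomic for all finite $e$.
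\end{rem}

\begin{thm}[The Independence Theorem]\label{IndTh}
Let $T$ be a non-empty finite set of integers $\geq 2$. For each $n\in T$, choose $e(n)\in\N\cup\{\infty\}$. Let $p$ be a prime, congruent to $1$ modulo every element of $T$. Then there exists a pro-$p$-group $G$ with the following properties.
\begin{enumerate}
\item The pair $(G,\Z_p)$ is $(1,\infty)$-cyclotomic.
\item If $n\notin T$, then $H^n(H,\F_p)$ is generated by symbols for every closed subgroup $H\subset G$. In particular, $(G,\Z_p)$ is $(n,\infty)$-cyclotomic.
\item If $n\in T$, then $H^n(G,\F_p)$ is not generated by quasi-symbols.
\item If $n\in T$, then $(G,\Z_p)$ is $(n,e)$-cyclotomic if and only if $e\leq e(n)$.
\end{enumerate}
\end{thm}

When $T$ has one element, $G$ is the maximal pro-$p$ Galois group of an explicit field.

Two more notions enter the next statement. The first is smoothness. By \cite[Theorem A]{DCF1}, a group that fits into a $(1,1)$-cyclotomic pair is $(1,1)$-smooth. All that we need about an $(n,1)$-smooth group $G$ is the following special case of the definition \cite[\S 6]{DCF1}: every class in $H^n(G,\F_p)$ lifts to $\Z/p^2$, twisted by some character $G\to 1+p\Z/p^2\Z$ which may depend on the class.

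The second is due to Serre. Let $\Pi$ be a finite $p$-group, and $M$ a finite $\Pi$-module of $p$-power order. We call $z\in H^n(\Pi,M)$ \textit{negligible} if it vanishes under every continuous homomorphism to $\Pi$ from the absolute Galois group of a field containing $\Q(\mu_{p^\infty})$.

\begin{coro}\label{corostep}
Let $d\geq 2$ be an integer, and let $p$ be a prime congruent to $1$ modulo $d$.
\begin{enumerate}
\item For every $n\geq d$, there is a pro-$p$-group $G'$ such that $(G',\Z_p)$ is $(1,\infty)$-cyclotomic, the cohomology of every closed subgroup is generated by symbols in all degrees $<d$, and $G'$ is not $(n,1)$-smooth.
\item There is a pro-$p$-group $G$ such that $(G,\Z_p)$ is $(n,\infty)$-cyclotomic for all $n$, every negligible class vanishes under every continuous homomorphism $G\to\Pi$, and $H^d(G,\F_p)$ is not generated by quasi-symbols.
\end{enumerate}
\end{coro}

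\begin{rem}
One may take $d=2$ for every odd prime. So, for $p$ odd, both assertions of \cite[Theorem 2.1]{DCF3} fail in every degree $n\geq 2$. The Smoothness Conjecture fails too, as do item (2) of the Symbols Conjecture and its weakening (2b) in \cite[\S 5]{DCF3}. Item (2) of the Corollary shows that the implication of Merkurjev and Gille does not hold one group at a time.
\end{rem}

Theorem \ref{IndTh} and Corollary \ref{corostep} are proved in section \ref{secgen}. In sections \ref{sectype} and \ref{secone}, we fix an integer $d\geq 2$ and a prime $p\equiv 1 \pmod d$. Thus $p$ is odd.

\section{The cohomology of fields of type $d$.}\label{sectype}

\subsection{Fields of type $d$.}\quad\\
Fix $\varpi\in\overline\Q_p$ with $\varpi^{p-1}=-p$. It is classical that $\Q_p(\varpi)=\Q_p(\mu_p)$. Fix a compatible system of $p$-power roots of $\varpi$, so that $\varpi^r$ is defined for $r\in\Z[1/p]$. Valuations are real-valued and normalised by
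\[v(\varpi)=1,\qquad v(p)=p-1.\]
The value group of a valued field $E$ is denoted by $\Gamma_E$.

\begin{defi}
A valued extension $E$ of $\Q_p$ is of type $d$ if:
\begin{enumerate}
\item $E$ is henselian, and its residue field is algebraic over $\F_p$;
\item $E$ contains $\varpi^{dr}$ for every $r\in\Z[1/p]$;
\item $\Gamma_E\cap\Z[1/p]=d\,\Z[1/p]$.
\end{enumerate}
\end{defi}

Denote by $E(p)$ the maximal Galois pro-$p$-extension of $E$.

\begin{rem}\label{remher}
If $E$ is of type $d$, so is every field $E'$ between $E$ and $E(p)$. Indeed, over a henselian field, the ramification index of a finite extension divides its degree. Hence $\Gamma_{E'}/\Gamma_E$ is $p$-primary torsion, and condition (3) is inherited.
\end{rem}

For the rest of this section, $E$ is a field of type $d$. Put
\[K:=E(\varpi)=E(\mu_p),\qquad \Delta:=\Gal(K/E).\]
By (2) and (3), and because $\mu_d\subset\Z_p$, the extension $K/E$ is cyclic and totally ramified of degree $d$. The formula $\sigma(\varpi)=\omega(\sigma)\varpi$ defines an isomorphism $\omega:\Delta\to\mu_d$. For a primitive $p$-th root of unity $\zeta$, both $\zeta-1$ and $\varpi$ are uniformisers of $\Q_p(\mu_p)$. Therefore $\Delta$ acts on $\mu_p$ via $\omega$. For $j\in\Z/d$, introduce the projector
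\[\pi_j:=\frac1d\sum_{\sigma\in\Delta}\omega(\sigma)^{-j}\sigma\in\Z_p[\Delta],\]
and put $K_j:=\pi_jK=\varpi^jE$. Note that $v(\pi_ja)\geq v(a)$ for $a\in K$.

Since $\Z[1/p]=\Z+d\,\Z[1/p]$, all the elements $\varpi^r$ belong to $K$. We shall use three of their properties.
\begin{itemize}
\item They are $p$-th powers in $K$.
\item One has $\varpi^r\in K_j$ for $r\in j+d\,\Z[1/p]$.
\item For each $j$, these exponents $r$ are dense in $\R$.
\end{itemize}

Put $k_n:=K^M_n(K)/p$. As $p$ is odd, elements of $k_1$ have square zero in the ring $k_*$. Upon choosing $\zeta$, the theorem of Rost and Voevodsky identifies $k_*$ with $H^*(K,\F_p)$. Taking $\Delta$-invariants, and keeping track of the twist, one gets an isomorphism of graded rings
\begin{equation}\label{eqeigen}
\bigoplus_n H^n(E,\F_p)\simeq\bigoplus_n\pi_nk_n.
\end{equation}
Set $P:=\pi_1k_1$. Under (\ref{eqeigen}), the span of the symbols of degree $n$ corresponds to $P^n$, the span of the products of $n$ elements of $P$.

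\subsection{The filtration by principal units.}

\begin{defi}
For $a\in K$ with $v(a)>0$, put $[a]:=\{1-a\}\in k_1$. For a real number $t>0$, let $\Fil^t\subset k_*$ be the ideal generated by the $[a]$ with $v(a)\geq t$. Let $I$ be the union of these ideals. Their parts of degree $n$ are denoted by $\Fil^t_n$ and $I_n$.
\end{defi}

These ideals are $\Delta$-stable. Observe that $\Fil^t_1$ is the image of the group of units $1-a$ with $v(a)\geq t$. One has
\begin{equation}\label{eqtop}
\Fil^t=0\quad\text{for } t>p.
\end{equation}
Indeed, $\varpi^{-p}((1+\varpi X)^p-1)$ is an integral polynomial that reduces to $X^p-X$. So Hensel's Lemma shows that $1-a$ is a $p$-th power if $v(a)>p$.

\begin{lem}\label{lemquot}
The formula $\{y_1,\ldots,y_n\}\mapsto v(y_1)\wedge\ldots\wedge v(y_n)$ defines a homomorphism
\[\lambda:K^M_n(K)\to\Lambda^n\Gamma_K.\]
It induces an isomorphism $k_n/I_n\simeq\Lambda^n(\Gamma_K/p)=\Lambda^n(\Gamma_E/p)$. In particular, $\Delta$ acts trivially on $k_n/I_n$, and $P\subset I_1$.
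\end{lem}

\begin{dem}
For $y\neq0,1$, the values $v(y)$ and $v(1-y)$ are equal, or one of them is zero. Hence $\lambda$ is well defined. Modulo $p$, it kills $I$. The residue field is perfect, so $k_1/I_1=\Gamma_K/p$. The ring $k_*/I$ is generated by this group, whose elements have square zero. It is thus a quotient of $\Lambda^*(\Gamma_K/p)$, and $\lambda$ is inverse to the quotient map. Finally, $\Gamma_K/\Gamma_E$ has order prime to $p$, and $\omega\neq1$.
\end{dem}

\begin{lem}\label{lemprod}
Let $s,t>0$.
\begin{enumerate}
\item One has $\Fil^s\cdot\Fil^t\subset\Fil^{s+t}$.
\item For $a_1,\ldots,a_n\in K^\times$ of valuation $\geq s$, with product $z$, one has
\[[a_1]\cdots[a_n]\equiv[z]\,\{a_1,\ldots,a_{n-1}\}\pmod{\Fil^{v(z)+s}}.\]
\item The map $a\mapsto[a]$, from $\{a\in K,\ v(a)>s\}$ to $k_1/\Fil^{2s}_1$, is $\Z_p[\Delta]$-linear.
\end{enumerate}
\end{lem}

\begin{dem}
Let $a,b\in K^\times$ have positive valuation. Since
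\[\frac{1-a}{1-ab}+\frac{a(1-b)}{1-ab}=1,\]
the Steinberg relation gives $([a]-[ab])(\{a\}+[b]-[ab])=0$. Using $[a]\{a\}=0$, this becomes
\[[a][b]=[ab]\,(\{a\}+[b]-[a]).\]
Item (1) follows. Applying it to $[ab][b]$ and $[ab][a]$, one gets item (2) for $n=2$. For $n>2$, one deduces
\[[a_1]\cdots[a_n]\equiv[a_1]\cdots[a_{n-2}]\,[a_{n-1}a_n]\,\{a_{n-1}\}\pmod{\Fil^{v(z)+s}},\]
and concludes by induction. For (3), additivity follows from
\[(1-a)(1-b)=(1-a-b)\Big(1+\frac{ab}{1-a-b}\Big).\]
An additive map from a $\Z_p$-module to an $\F_p$-vector space is $\Z_p$-linear, and equivariance is clear.
\end{dem}

\subsection{Moving eigenvalues.}\quad\\
The next statement is the heart of the paper. Multiplying one entry of a product by $\varpi^r$, and another by $\varpi^{-r}$, changes their eigenvalues. For small $r$, it does not change the leading term of the product.

\begin{prop}\label{propgen}
For every $n\geq1$, one has $\pi_nI_n=P^n$.
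\end{prop}

\begin{dem}
The inclusion $P^n\subset\pi_nI_n$ holds because $P\subset I_1$. For the converse, let $t>0$. Put
\[s:=\frac{2t}{2n+1},\qquad t':=(n+1)s=\frac{2n+2}{2n+1}\,t.\]
Note that $ns<t$. We prove that
\begin{equation}\label{eqstep}
\pi_n\Fil^t_n\subset P^n+\pi_n\Fil^{t'}_n.
\end{equation}
By (\ref{eqtop}), finitely many applications of (\ref{eqstep}) then give the result. Below, congruences are modulo $\Fil^{t'}_n$.

\textit{Step 1.} The group $\Fil^t_n$ is spanned by elements $[z]\{a_1,\ldots,a_{n-1}\}$, with $z\neq 0$ and $v(z)\geq t$. Multiplying $a_i$ by some $\varpi^r$ does not change its class. Since $(n-1)s<t-s$, we may thus assume that
\[v(a_i)>s\quad(i<n),\qquad v(a_1\cdots a_{n-1})<t-s.\]
Then $a_n:=z/(a_1\cdots a_{n-1})$ has valuation $>s$. By Lemma \ref{lemprod}(2), our element is congruent to $[a_1]\cdots[a_n]$.

\textit{Step 2.} By items (1) and (3) of Lemma \ref{lemprod}, the class of $[a_1]\cdots[a_n]$ modulo $\Fil^{t'}_n$ is additive in each $a_i$, as long as all entries have valuation $>s$. Write $a_i=\sum_j\pi_ja_i$. We get a sum of products with $0\neq a_i\in K_{j_i}$ and $v(a_i)>s$. For such a product, the same two items give
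\begin{equation}\label{eqproj}
[a_1]\cdots[a_n]\equiv(\pi_{j_1}[a_1])\cdots(\pi_{j_n}[a_n]).
\end{equation}
The right side lies in $\pi_{j_1+\ldots+j_n}k_n$. After applying $\pi_n$, only the products with $j_1+\ldots+j_n=n$ in $\Z/d$ remain.

\textit{Step 3.} Consider one of these. Pick integers $m_i\equiv1-j_i\pmod d$, with sum zero. For $N$ large, put
\[a_i':=\varpi^{m_i/p^N}a_i.\]
Then $v(a'_i)>s$. Because $p\equiv1\pmod d$, one has $a_i'\in K_1$. Moreover $\{a_i'\}=\{a_i\}$, and the $a_i'$ have the same product as the $a_i$. Applying Lemma \ref{lemprod}(2) twice, and then (\ref{eqproj}), we get
\[[a_1]\cdots[a_n]\equiv[a'_1]\cdots[a'_n]\equiv(\pi_1[a'_1])\cdots(\pi_1[a'_n])\in P^n.\]
So $\pi_n\Fil^t_n\subset P^n+\Fil_n^{t'}$. Applying $\pi_n$ once more proves (\ref{eqstep}).
\end{dem}

\begin{coro}\label{coroindec}
Let $n\geq1$. The quotient of $H^n(E,\F_p)$ by the span of symbols is isomorphic to $\Lambda^n(\Gamma_E/p)$ if $d$ divides $n$, and is zero otherwise.
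\end{coro}

\begin{dem}
By (\ref{eqeigen}) and Proposition \ref{propgen}, this quotient is $\pi_n(k_n/I_n)$. Apply Lemma \ref{lemquot}.
\end{dem}

\subsection{Passing to the maximal pro-$p$ quotient.}

\begin{prop}\label{propinf}
Let $E$ be of type $d$. Put $H:=\Gal(E(p)/E)$. For every finite $H$-module $M$ of $p$-power order, inflation
\[H^n(H,M)\to H^n(E,M)\]
is an isomorphism for all $n$.
\end{prop}

\begin{dem}
By the Hochschild-Serre spectral sequence and d\'evissage, it suffices to show that $H^n(E(p),\F_p)=0$ for $n\geq1$. By Remark \ref{remher}, we may assume that $E=E(p)$. Then $H^1(E,\F_p)=0$, that is, $P=0$. All symbols vanish. By Corollary \ref{coroindec}, it remains to prove that $\Gamma_E$ is $p$-divisible.

Let $y\in E^\times$. Choose $r\in1+d\,\Z[1/p]$ such that $a:=\varpi^ry\in K_1$ satisfies $0<v(a)<1$. Choose $s$ with $s<v(a)<2s$. By Lemma \ref{lemprod}(3), the element $[a]$ is congruent to $\pi_1[a]=0$ modulo $\Fil^{2s}_1$. In other words,
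\[(1-a)(1-a')=w^p,\qquad\text{with } v(a')\geq 2s,\ w\in K^\times.\]
Then $v(w^p-1)=v(a)$, and $w=1+b$ with $v(b)>0$. But $w^p-1-b^p$ has valuation $>v(p)>v(a)$. Therefore $v(a)=p\,v(b)$. Since $r\in p\Gamma_K$, we get $v(y)\in p\Gamma_K$. As $\Gamma_E/p=\Gamma_K/p$, this means that $v(y)\in p\Gamma_E$.
\end{dem}

\begin{rem}
The vanishing just proved is in the spirit of the theory of deeply ramified fields of Coates and Greenberg \cite{CG}, which we do not use.
\end{rem}

\section{Proof of the Independence Theorem, for a single degree.}\label{secone}

In this section $T=\{d\}$, and we write $e\in\N\cup\{\infty\}$ for $e(d)$.

\subsection{The field $F_{d,e}$.}\quad\\
Let $\kappa:\Gal(\overline\Q_p/\Q_p)\to1+p\Z_p$ be the pro-$p$ part of the cyclotomic character. Let $\psi$ be the unramified character that sends Frobenius to $1+p^{e+1}$. [For $e=\infty$, take $\psi=1$.]

Let $F_1$ be the field generated over $\Q_p$ by the $\varpi^{dr}$, for $r\in\Z[1/p]$. It is totally ramified over $\Q_p$, with value group $d\,\Z[1/p]$. Let $F_0/F_1$ be the pro-$p$-extension cut out by the character $\kappa\psi^{-1}$.

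\begin{lem}\label{lembase}
The field $F_0$ has value group $d\,\Z[1/p]$ and residue field $\F_p$.
\end{lem}

\begin{dem}
The group $\Gamma_{F_1}$ is $p$-divisible, and $\Gamma_{F_0}/\Gamma_{F_1}$ is $p$-primary torsion. This gives the first assertion.

For $k\geq0$, put $M_k:=\Q_p^{\nr}(\varpi^{1/p^k})$. This field is discretely valued, with uniformiser $\varpi^{1/p^k}$. We claim that $\zeta$ is not a $p$-th power in $M_k$. For $k=0$, this holds because $\Q_p(\mu_{p^2})/\Q_p(\mu_p)$ is ramified. By Kummer theory, the kernel of $M_k^\times/p\to M_{k+1}^\times/p$ is generated by the class of a uniformiser. So it contains no non-trivial class of a unit, and the claim follows by induction.

Thus $F_1^{\nr}(\mu_p)=\bigcup_kM_k$ does not contain $\mu_{p^2}$. Consequently, $\kappa$ maps the inertia group of $F_1$ onto $1+p\Z_p$. The absolute Galois group of $F_1$ contains a lift of Frobenius. Multiplying it by an element of inertia, we get one on which $\kappa=\psi$. This lift fixes $F_0$.
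\end{dem}

\begin{defi}
Choose real numbers $\gamma_1,\ldots,\gamma_d$ such that $1,\gamma_1,\ldots,\gamma_d$ are linearly independent over $\Q$. Extend $v$ to $F_0(x_1,\ldots,x_d)$ by
\[v\Big(\sum_\alpha c_\alpha x^\alpha\Big):=\min_\alpha\big(v(c_\alpha)+\alpha_1\gamma_1+\ldots+\alpha_d\gamma_d\big).\]
Let $F=F_{d,e}$ be the henselisation of this valued field. Put
\[G=G_{d,e}:=\Gal(F(p)/F).\]
\end{defi}

The field $F$ has residue field $\F_p$, and value group
\[\Gamma_F=d\,\Z[1/p]\oplus\Z\gamma_1\oplus\ldots\oplus\Z\gamma_d.\]
It is of type $d$. Over $F(\mu_p)$, the cyclotomic character equals $\psi$. In particular, $F(\mu_{p^m})/F(\mu_p)$ is unramified for all $m$, and trivial for $m\leq e+1$.

Let $H\subset G$ be a closed subgroup, with fixed field $E$. Then $E$ is of type $d$, and $E(p)=F(p)$. We identify the cohomology of $H$ with that of $E$, by Proposition \ref{propinf}.

\subsection{What holds...}

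\begin{lem}\label{lemnorm}
Let $F\subset E\subset F(p)$, and put $K=E(\mu_p)$. Let $K'/K$ be a finite unramified extension. Then $\Cor:H^1(K',\F_p)\to H^1(E,\F_p)$ is onto.
\end{lem}

\begin{dem}
Let $\xi\in H^1(E,\F_p)$. Since $P\subset I_1$, its restriction to $K$ is the Kummer class of a principal unit $u$. Pick an integral element $w\in K'$ of trace $1$. Then $N_{K'/K}(1+wX)=1+X+X^2q(X)$, for an integral polynomial $q$. By Hensel's Lemma, $u$ is a norm from $K'$. Hence $\Res_K(\xi)$ is a corestriction from $K'$, and so is $\Cor_{K/E}\Res_K(\xi)=d\,\xi$.
\end{dem}

\begin{prop}\label{propgood}
The following holds.
\begin{enumerate}
\item The pair $(G,\Z_p)$ is $(1,\infty)$-cyclotomic.
\item For $n\neq d$, and every closed subgroup $H\subset G$, the group $H^n(H,\F_p)$ is generated by symbols.
\item The pair $(G,\Z_p)$ is $(d,e)$-cyclotomic.
\end{enumerate}
\end{prop}

\begin{dem}
Let $H$ be a closed subgroup, with fixed field $E$. Put $K=E(\mu_p)$. By Remark \ref{remdev}, it is enough to consider finite depths.

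(1) The extension $K':=K(\mu_{p^m})$ of $K$ is unramified. By Kummer theory, all classes in $H^1(K',\F_p)$ lift to $H^1(K',\Z/p^m)$. By Lemma \ref{lemnorm}, the same is true over $E$.

(2) The group $\Gamma_E$ lies between $\Gamma_F$ and $\Gamma_F[1/p]$. Its quotient by the $p$-divisible subgroup $d\,\Z[1/p]$ is torsion-free of rank $d$. Hence $\Gamma_E/p$ has dimension at most $d$. If $n\neq d$ is a positive multiple of $d$, it follows that $\Lambda^n(\Gamma_E/p)=0$. Apply Corollary \ref{coroindec}.

(3) Let $m\leq e+1$ be finite. Then $\mu_{p^m}\subset K$. Classes in $H^d(K,\F_p)$ are sums of Galois symbols, so they lift to $H^d(K,\Z/p^m)$. Since $[K:E]$ is prime to $p$, corestriction from $K$ to $E$ is onto.
\end{dem}

\subsection{... and what fails.}\quad\\
From now on, $K=F(\mu_p)$. The element $\{x_1,\ldots,x_d\}\in k_d$ is $\Delta$-invariant, and $\pi_d=\pi_0$. By (\ref{eqeigen}), it defines a class
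\[c\in H^d(G,\F_p).\]

\begin{prop}\label{propbad}
The class $c$ is not a sum of quasi-symbols. If $e$ is finite, it does not lift to $H^d(G,\Z/p^{e+2})$.
\end{prop}

\begin{dem}
Let $K_\infty/K$ be the unramified $\Z_p$-extension. It exists because the residue field of $K$ is $\F_p$. Denote its Frobenius automorphism by $\phi$. The field $K_\infty$ contains $\mu_{p^\infty}$, on which $\phi$ acts by $\psi(\phi)$. Its value group is $\Gamma_K$, and $\Lambda^d(\Gamma_K/p^m)$ is free of rank one over $\Z/p^m$, with basis $\gamma_1\wedge\ldots\wedge\gamma_d$.

Fix compatible generators of the groups $\mu_{p^m}$, starting with $\zeta$. Composing the inverse of the Galois symbol with the map $\lambda$ of Lemma \ref{lemquot}, one gets homomorphisms
\[\lambda_m:H^d(K_\infty,\Z/p^m)\to\Z/p^m,\]
compatible with reduction. Since $\phi$ preserves the valuation, they satisfy
\begin{equation}\label{eqlambda}
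\lambda_m(\phi z)=\psi(\phi)^{-d}\lambda_m(z),\qquad\lambda_1(\Res_{K_\infty}c)=1.
\end{equation}

Suppose that $c$ lifts modulo $p^m$. The restriction of a lift to $K_\infty$ is fixed by $\phi$, and $\lambda_m$ sends it to a unit. By (\ref{eqlambda}), one has $\psi(\phi)^d\equiv1\pmod{p^m}$. As $d$ is prime to $p$, this forces $m\leq e+1$. The second assertion is proved.

Let $\alpha\in H^1(G,\F_p)$ be the unramified character that sends Frobenius to $1$. We claim that $\alpha\cup c\neq0$. Because $\Z_p$ has cohomological dimension one, the Hochschild-Serre spectral sequence gives an injection
\[H^d(K_\infty,\F_p)/(\phi-1)=H^1(\Z_p,H^d(K_\infty,\F_p))\to H^{d+1}(K,\F_p).\]
It sends the class of $\Res_{K_\infty}c$ to $\pm\Res_K(\alpha\cup c)$. By (\ref{eqlambda}), the form $\lambda_1$ factors through the left side, and does not vanish on this class. The claim follows.

On the other hand, $\alpha$ kills every quasi-symbol. Indeed, let $H\subset G$ be open, with fixed field $E$, and let $\xi_1,\ldots,\xi_d\in H^1(H,\F_p)$. By Lemma \ref{lemnorm}, the class $\xi_1$ is a corestriction from a finite extension of $E$ over which $\alpha$ vanishes. The projection formula gives $\Res_H(\alpha)\cup\xi_1=0$. Using it again,
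\[\alpha\cup\Cor_H^G(\xi_1\cup\ldots\cup\xi_d)=\Cor_H^G(\Res_H(\alpha)\cup\xi_1\cup\ldots\cup\xi_d)=0.\]
So $c$ is not a sum of quasi-symbols.
\end{dem}

Propositions \ref{propgood} and \ref{propbad} prove Theorem \ref{IndTh} for $T=\{d\}$. [Symbols lift to any depth, because classes of degree one do.]

\section{Proof of the Independence Theorem, general case.}\label{secgen}

\subsection{Proof of Theorem \ref{IndTh}.}\quad\\
For $d\in T$, put $G_d:=G_{d,e(d)}$. Let $G$ be the free pro-$p$ product of the $G_d$.

Let $H\subset G$ be open. By the Kurosh subgroup theorem \cite[Chapter IV, \S 2]{NSW}, it is the free product of finitely many groups $H_i$. Each of them is either a free pro-$p$-group, or isomorphic to an open subgroup of some $G_d$. For $n,m\geq1$, restriction is an isomorphism
\[H^n(H,\Z/p^m)\simeq\bigoplus_iH^n(H_i,\Z/p^m);\]
see \cite[Chapter IV, \S 1]{NSW}. Its inverse is the sum of the inflations along the retractions $H\to H_i$. Therefore, lifting to a given depth and generation by symbols both pass from the $H_i$ to $H$, in each degree. Free pro-$p$-groups have both properties, in all degrees and depths.

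Proposition \ref{propgood} now gives item (1), and item (2) for open subgroups. The case of closed subgroups follows by a direct limit. It also gives the `if' part of item (4): for $n\in T$, the pair $(G_n,\Z_p)$ is $(n,e(n))$-cyclotomic, and $(G_d,\Z_p)$ is $(n,\infty)$-cyclotomic for $d\neq n$.

Let $n\in T$. Inflate the class $c\in H^n(G_n,\F_p)$ along the retraction $G\to G_n$. The resulting class restricts to $c$ on $G_n$. Restriction preserves liftability. By the double coset formula, it also sends quasi-symbols to sums of quasi-symbols. Item (3) and the `only if' part of item (4) thus follow from Proposition \ref{propbad}.\hfill$\square$

\subsection{Proof of Corollary \ref{corostep}.}\quad\\
(1) Put $G:=G_{d,0}$ and $G':=\Z_p^n\times G$. Let $H'\subset G'$ be open. Let $H$ be its image in $G$, and put $N:=H'\cap\Z_p^n$. There is a continuous homomorphism $f:H\to\Z_p^n/N$ such that
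\[H'=\{(z,h)\in \Z_p^n\times H,\ z+N=f(h)\}.\]
By Proposition \ref{propgood}(1) and Remark \ref{remdev}, $f$ lifts to a continuous homomorphism $H\to\Z_p^n$. Hence $H'\simeq N\times H$. It follows that $(G',\Z_p)$ is $(1,\infty)$-cyclotomic. By the K\"unneth formula, $H^*(H',\F_p)$ is generated by symbols in degrees $<d$. Again, this passes to closed subgroups.

Let $t_1,\ldots,t_n\in H^1(G',\F_p)$ be the coordinates of $\Z_p^n$, modulo $p$. Then $H^*(G',\F_p)$ is a free $H^*(G,\F_p)$-module, with basis the square-free monomials in the $t_i$. Put $\tau:=t_{d+1}\cdots t_n$, and
\[c':=(c+t_1\cdots t_d)\,\tau\in H^n(G',\F_p).\]
Suppose that $c'$ lifts to $\Z/p^2$, twisted by the character $1+pb$, where $b\in H^1(G',\F_p)$. Denoting by $\beta$ the untwisted Bockstein, this means that $\beta(c')+bc'=0$. Write $b=b_0+\sum l_it_i$, with $b_0\in H^1(G,\F_p)$ and $l_i\in\F_p$. Since $\beta(t_i)=0$, we get
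\[(\beta(c)+b_0c)\,\tau+\sum_{i\leq d}l_i\,t_i\,c\,\tau+b_0\,t_1\cdots t_n=0.\]
Because $d\geq2$, the monomials $\tau$, $t_i\tau$ and $t_1\cdots t_n$ are distinct. Hence $b_0=0$, and then $\beta(c)=0$. This contradicts Proposition \ref{propbad}.

(2) Take $G:=G_{d,\infty}$, and $F:=F_{d,\infty}$. Only the assertion on negligible classes remains to be checked. The field $K=F(\mu_p)$ contains $\mu_{p^\infty}$, so a negligible class vanishes over $K$. The map $H^n(G,M)\to H^n(K,M)$ is injective, by Proposition \ref{propinf} and because $[K:F]$ is prime to $p$.\hfill$\square$

\section{What next?}

Theorem \ref{IndTh} has two limitations. First, for a given prime $p$, it only isolates degrees that divide $p-1$. The reason is that $d$ is the order of a character with values in $\F_p^\times$. We do not know whether this is an artefact of the construction.

\begin{qu}
Let $(G,\Z_p)$ be a $(1,\infty)$-cyclotomic pair, with $G$ a pro-$p$-group. Assume that $H^n(H,\F_p)$ is generated by symbols, for all open $H\subset G$ and all $n\leq p-1$. Is it then so generated for all $n$?
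\end{qu}

By Theorem \ref{IndTh} with $T=\{p-1\}$, the bound $p-1$ cannot be lowered when $p$ is odd. For $p=2$ the assumption on symbols is void, and a positive answer would show that generation by symbols does follow from Kummer theory at that prime.

Second, we have dealt with generators and not with relations. For the class of all fields, surjectivity of the Galois symbol is equivalent to its bijectivity \cite{Gi}. For a single group, these are separate matters.

\begin{qu}
In degrees $<d$, are the relations among symbols, in the cohomology of closed subgroups of $G_{d,e}$, those predicted by item (3) of the Symbols Conjecture?
\end{qu}

\end{document}
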